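\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\lk}{lk}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\title{The minimum volume of a random spanning sphere in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the $d$-simplices on $n$ vertices independent volumes, uniform in $[0,1]$. For every $d\ge2$, we show that the least volume of a spanning $d$-sphere is $(a_d+o(1))n^{1-1/d}$ with high probability, for an explicit constant $a_d$. This solves a problem of Georgakopoulos, Haslegrave and Larsson Danielsson, whose bounds left open the constant for $d=2$ and the exponent for $d\ge3$. The upper bound adapts the analysis of dense overlaps that Makai, Pasch, Petrova and Schiller developed for powers of Hamilton cycles. The lower bound rests on an estimate for the number of triangulated spheres that holds in all dimensions and is tight for stacked spheres. We also obtain the sharp threshold for a spanning sphere in the Linial--Meshulam complex of any dimension.
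\end{abstract}

\section{Introduction}
The random travelling salesman problem asks for the cheapest Hamilton cycle in a complete graph with independent uniform edge costs. Frieze~\cite{frieze} showed that its cost is close to that of the cheapest $2$-factor, and W\"astlund~\cite{wastlund} found the limiting constant. A Hamilton cycle is a spanning circle, so its natural counterpart in dimension $d$ is a spanning sphere.\footnote{A \emph{spanning $d$-sphere} is a simplicial complex with vertex set $[n]=\{1,\dots,n\}$ that is homeomorphic to $\mathbb S^d$.} Luria and Tessler~\cite{LT} proved that spanning $2$-spheres appear in the Linial--Meshulam complex\footnote{The complex $Y_d(n,p)$ has a complete $(d-1)$-skeleton on $[n]$ and contains each $d$-simplex independently with probability $p$.} $Y_2(n,p)$ at the sharp threshold $\sqrt{27e/(256n)}$.

Georgakopoulos, Haslegrave and Larsson Danielsson~\cite{GHL} posed the weighted problem. Every $d$-simplex on $[n]$ receives an independent volume, uniform in $[0,1]$, and one asks for the least total volume $M_{n,d}$ of a spanning $d$-sphere. They located $M_{n,2}$ up to a factor $e/2$ and proved $M_{n,d}=O(n^{1-1/d})$ for all $d$. Their lower bounds have order $n^{13/21}$ for $d=3$ and constant order for $d=4$, and they are conditional for $d\ge5$.

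The obstacle for $d\ge3$ is enumerative. A sphere on $n$ vertices may have far more than $n$ facets, and a first moment argument must control how many such spheres there are. Gromov~\cite{gromov} asked whether the number of triangulations of $\mathbb S^d$ is exponential in the number of facets; see~\cite{DP} for a recent account and~\cite{CP} for superexponential upper bounds. As shown in~\cite{GHL}, a positive answer would give the order of $M_{n,d}$. In this paper, we determine $M_{n,d}$ asymptotically without answering Gromov's question. Let
\[
\gamma_2=\frac{256}{27},\qquad \gamma_d=\frac{(d+1)^{d+1}}{d^d}\quad(d\ge3),\qquad a_d=\frac de\Big(\frac e{\gamma_d}\Big)^{1/d}.
\]

\begin{theorem}\label{thm:main}
For every $d\ge2$, we have $M_{n,d}=(a_d+o(1))n^{1-1/d}$ whp.\footnote{\emph{With high probability}: with probability tending to $1$ as $n\to\infty$.} More precisely, for fixed $a>0$, the number of spanning $d$-spheres of volume at most $an^{1-1/d}$ is whp zero if $a<a_d$, and whp $(a/a_d+o(1))^{dn}$ if $a>a_d$.
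\end{theorem}

A $d$-sphere on $n$ vertices has at least $N_0=dn-(d+2)(d-1)$ facets. The lower bound in Theorem~\ref{thm:main} comes from the following estimate, by which each further facet is worth less than a factor $n^{1/d}$.

\begin{theorem}\label{thm:count}
For every $d\ge3$ there is $\theta<1/d$ such that, uniformly in $\xi\ge0$, there are at most $(\gamma_d+o(1))^n\,n^{\theta\xi}$ isomorphism classes of triangulations of $\mathbb S^d$ with $n$ vertices and $N_0+\xi$ facets.
\end{theorem}

The same arguments extend the theorem of Luria and Tessler to all dimensions.

\begin{theorem}\label{thm:threshold}
Let $d\ge2$, $p^*=(e/(\gamma_dn))^{1/d}$ and $\varepsilon>0$. Then whp $Y_d(n,p)$ contains no spanning $d$-sphere if $p\le(1-\varepsilon)p^*$, and whp it contains one if $p\ge(1+\varepsilon)p^*$.
\end{theorem}

\subsection{Proof strategy}
To find cheap spheres, we expand a second moment over subcomplexes, as Riordan~\cite{riordan} did for graphs. Makai, Pasch, Petrova and Schiller~\cite{MPPS} made this expansion sharp for powers of Hamilton cycles with the following idea. A sparse overlap can afford a crude count of its embeddings. A dense overlap splits into few rigid pieces, so it has few embeddings, and there are few such overlaps. We apply their idea to spheres made of a power of a path with a random filling attached at every position. A rigid piece now also determines all the fillings along it, which produces the constant $\gamma_d$. The same structure lets us constrain the volume block by block, which removes the factor $e/2$.

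For Theorem~\ref{thm:count}, we simplify a sphere by local moves and by splitting connected sums. These steps are cheap to undo, so it remains to count irreducible spheres. For $d\le4$, we use local gluings in the manner of~\cite{DJ,BZ,benedetti}, together with an inequality for $2$-spheres in the style of~\cite{BDSS}. For $d\ge5$, we reveal the facets in a random lexicographic order. A facet with two earlier neighbours can usually be described without naming any vertex, and we show that fewer than $1/d$ names per facet suffice on average. Random orders are used similarly to find small contagious sets in bootstrap percolation~\cite{reichman}. The margin is smallest for $d=5$ and $d=6$, where one local configuration needs a separate analysis.

\section{Preliminaries and proof outline}
Section~\ref{sec:notation} collects definitions and standard facts. In Section~\ref{sec:proof} we state the main intermediate results and derive the existence of cheap spheres from them. Section~\ref{sec:overview} describes the remaining sections.

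\subsection{Notions and notation}\label{sec:notation}
We fix $d$ and write $\gamma=\gamma_d$. The letter $C$ denotes constants that depend only on the fixed parameters and may change between occurrences. We write $F-x+y$ for $(F\setminus\{x\})\cup\{y\}$, $\partial B$ for the complex of proper subsets of $B$, $*$ for the join and $\lk\sigma$ for the link of a face $\sigma$. Faces with $d+1$, $d$ and $d-1$ vertices are \emph{facets}, \emph{ridges} and \emph{hinges}. Two facets are \emph{adjacent} if they share a ridge; this defines the \emph{dual graph}. The \emph{degree} $\ell(\tau)$ of a hinge $\tau$ is the number of facets containing it, and $f_i$ is the number of $i$-dimensional faces. We often use
\begin{equation}\label{eq:binom}
\binom T{\le s}:=\sum_{i\le s}\binom Ti\le z^{-s}(1+z)^T\qquad(0<z\le1).
\end{equation}

We prove Theorem~\ref{thm:count} for the larger class of $\mathbb Z_2$-homology spheres, in which the link of every face $\sigma$, including $\emptyset$, has the $\mathbb Z_2$-homology of $\mathbb S^{d-|\sigma|}$. In the counting arguments, \emph{sphere} refers to this class. We use the following standard facts.
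\begin{itemize}
\item The class is invariant under homeomorphism and closed under taking links. Its members of dimension at most $2$ are topological spheres.
\item Every ridge lies in two facets and the dual graph is connected. Hence no sphere properly contains another of the same dimension, and a sphere with $N$ facets has at most $(d+1)!N$ automorphisms.
\item A \emph{missing facet} is a non-face with $d+1$ vertices whose proper subsets are all faces. A sphere with a missing facet is a connected sum $\Delta_1\#\Delta_2$ of two spheres.
\end{itemize}
To \emph{stack} on a facet is to replace it by the cone from a new vertex over its boundary. A \emph{stacked sphere} arises from the boundary of a simplex by repeated stacking. Outside any given facet, it has a vertex whose link is the boundary of a simplex. The \emph{excess} of a $d$-sphere $\Delta$ with $m$ vertices and $N$ facets is
\[
\xi(\Delta)=N-dm+(d+2)(d-1).
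\]
Both $\xi$ and $m-d-1$ are additive under connected sums. The lower bound theorem (see~\cite{kalai}, and~\cite{BD} for this generality) states that, for $d\ge3$, we have $f_1\ge(d+1)m-\binom{d+2}2$ and $\xi(\Delta)\ge0$, with $\xi(\Delta)=0$ if and only if $\Delta$ is stacked.

\subsection{Proof of the main result}\label{sec:proof}
The first moment halves of Theorems~\ref{thm:main} and~\ref{thm:threshold} are short consequences of Theorem~\ref{thm:count}, and we leave them to Appendix~\ref{sec:appendix}. For the other halves we construct a family $\mathcal S$ of spanning spheres.

A \emph{filling} of a $d$-simplex is a triangulation of it that does not subdivide its boundary. For $d\ge3$ we only allow fillings obtained by repeated stacking. Let $\phi_s$ be the number of fillings with $s$ interior vertices, up to renaming these vertices. For $d=2$, Tutte~\cite{tutte} proved $\phi_s=\frac{2(4s+1)!}{(s+1)!(3s+2)!}$. For $d\ge3$, fillings correspond to $(d+1)$-ary trees, so $\phi_s=\frac1{ds+1}\binom{(d+1)s}s$. In both cases $\phi_s^{1/s}\to\gamma$.

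Fix $\lambda>1$, let $p=\lambda p^*$, and fix $\gamma'\in(1,\gamma)$ with $\gamma'\lambda^d>\gamma$. Let $t$ be a constant so large that $\phi_s\ge(\gamma')^{s+1}$ for all $s\ge t$. For large $n$, choose $r$ and $t_1,\dots,t_r\in\{t,t+1\}$ with $r+d+1+\sum_jt_j=n$. We call $[r+d+1]$ the \emph{spine}, and split the other vertices into sets $U_j$ of size $t_j$. For $j\in[r]$, let
\[
\sigma_j=\{j,\dots,j+d+1\},\qquad G_j=\sigma_j\setminus\{j+1\}.
\]
The simplices $\sigma_j$ form a $(d+1)$-ball, and each $G_j$ is a facet of its boundary. A member of $\mathcal S$ is obtained from this boundary by replacing each $G_j$ by a filling with interior vertex set $U_j$. We use one fixed naming of each filling, so $|\mathcal S|=\prod_j\phi_{t_j}$. We call $\sigma_j\cup U_j$ the $j$-th \emph{block}. Each $S\in\mathcal S$ has $N_0$ facets, each lying in exactly one block. The number $b_j$ of facets in block $j$ does not depend on $S$, and $dt\le b_j\le C$.

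We identify spheres with their sets of facets. For $J\subset S$, let $v(J)$ be the number of vertices covered by $J$, and $c(J)$ the number of components of $J$, where facets that share a vertex are in the same component. The \emph{deficiency}
\[
\delta(J)=d\big(v(J)-c(J)\big)-|J|
\]
is additive over components. We think of $J$ as dense if $\delta(J)$ is much smaller than $v(J)$. An \emph{embedding} of $J$ into $S'$ is an injection on its vertices that maps facets to facets. The next lemma interpolates between the analogues of the sparse and the dense embedding bound of~\cite{MPPS}.

\begin{lemma}\label{lem:emb}
Let $J\subset S\in\mathcal S$. At most $C\delta(J)$ blocks contain both a facet of $J$ and a facet of $S\setminus J$. The expected number of embeddings of $J$ into a uniformly random $S'\in\mathcal S$ is at most $n^{c(J)}C^{\delta(J)}(\gamma')^{-v(J)}$.
\end{lemma}

Summing over $J$ gives the second moment estimate, with room for a constant loss per unit of deficiency.

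\begin{proposition}\label{prop:overlap}
Let $\Sigma$ be the image of a uniformly random member of $\mathcal S$ under an independent uniformly random permutation of $[n]$. For every constant $L\ge1$, uniformly in $S\in\mathcal S$,
\[
\E\big(p^{-|S\cap\Sigma|}L^{\delta(S\cap\Sigma)}\big)\le1+o(1).
\]
\end{proposition}

\begin{proof}[Proof of the existence statements in Theorems~\ref{thm:main} and~\ref{thm:threshold}]
Let $a>a_d$ and choose $1<\lambda<a/a_d$. Put $\mu=an^{-1/d}/d$, so that $e\mu=(a/a_d)p^*$. By Stirling's formula, we may take $t$ so large that $(\mu b)^b/b!\ge p^b$ for all $b\ge dt$. For $S\in\mathcal S$ and a permutation $\pi$, call $(S,\pi)$ \emph{cheap} if, for every $j$, the images of the facets in block $j$ have total volume at most $\mu b_j$. Then $\pi(S)$ has volume at most $\mu N_0\le an^{1-1/d}$. Every pair is cheap with the same probability
\[
q=\prod_j\frac{(\mu b_j)^{b_j}}{b_j!}\ge p^{N_0}.
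\]

Let $X$ count the cheap pairs. Condition on the volumes of the facets of a sphere $\Sigma$, and consider a block of $S$ with $b$ facets, of which $i$ lie in $\Sigma$. The constraint of $(S,\mathrm{id})$ on this block now holds with probability at most $(\mu b)^{b-i}/(b-i)!$. This exceeds the unconditional probability by a factor of at most $\mu^{-i}\le e^bp^{-i}$, and by a factor of at most $p^{-i}$ if $i\in\{0,b\}$. By Lemma~\ref{lem:emb}, the conditional probability that $(S,\mathrm{id})$ is cheap is therefore at most $q\,p^{-|S\cap\Sigma|}L^{\delta(S\cap\Sigma)}$ for a constant $L$. Proposition~\ref{prop:overlap} and symmetry give $\E(X^2)\le(1+o(1))\E(X)^2$. Hence whp $X\ge\frac12|\mathcal S|\,n!\,p^{N_0}$.

By Lemma~\ref{lem:emb} with $J=S$, any one sphere arises from at most $Cn|\mathcal S|(\gamma')^{-n}$ pairs. So whp there are at least $(\lambda^d\gamma'/\gamma-o(1))^n$ spanning spheres of volume at most $an^{1-1/d}$. Letting $\lambda\to a/a_d$ and $\gamma'\to\gamma$ gives the lower bound on their number in Theorem~\ref{thm:main}.

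For Theorem~\ref{thm:threshold}, take $\lambda=1+\varepsilon$ and let $X$ count the pairs with $\pi(S)\subset Y_d(n,p)$. Proposition~\ref{prop:overlap} with $L=1$ shows that whp $X>0$. Larger $p$ follow by monotonicity.
\end{proof}

We turn to Theorem~\ref{thm:count}, so let $d\ge3$. We use two kinds of \emph{moves} on a sphere $\Delta$.
\begin{itemize}
\item[(R1)] If $\sigma\ne\emptyset$ and $\lk\sigma=\partial B$, where $|B|>|\sigma|$ and $B$ is not a face, replace $\sigma*\partial B$ by $\partial\sigma*B$.
\item[(R2)] If a vertex $w$ has link $\partial B*\partial Z$, where $|B|=d-1$, $|Z|=3$ and $Z$ is not a face, replace $w*\partial B*\partial Z$ by $\partial B*Z$.
\end{itemize}
These are a bistellar flip and the inverse of a stellar subdivision, so they preserve the homeomorphism type. Both reduce the number of facets. Move (R1) with $|\sigma|=1$, called \emph{unstacking}, preserves the excess. Every other move reduces the excess, by $|B|-|\sigma|$ or by $d-2$. A sphere is \emph{irreducible} if it admits no move, has no missing facet and is not the boundary of a simplex.

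\begin{proposition}\label{prop:irr}
For every $d\ge3$ there is $\theta_0\in(0,1/d)$ such that the following holds. An irreducible sphere of excess $\xi$ has at most $C\xi$ facets. Up to isomorphism, at most $C^\xi n^{\theta_0\xi}$ irreducible spheres have excess $\xi$ and at most $n$ vertices.
\end{proposition}

\subsection{Overview of the rest of the paper}\label{sec:overview}
Section~\ref{sec:dense} proves Lemma~\ref{lem:emb} and Proposition~\ref{prop:overlap}. In Section~\ref{sec:reducible} we deduce Theorem~\ref{thm:count} from Proposition~\ref{prop:irr}. Section~\ref{sec:irr} proves the first assertion of that proposition, and the second for $d\in\{3,4\}$. Section~\ref{sec:high} proves the second for $d\ge5$.

\section{Dense subcomplexes}\label{sec:dense}
We first show that the deficiency bounds the number of places at which a subcomplex differs locally from $S$. Away from these places embeddings are rigid, which yields Lemma~\ref{lem:emb} and then Proposition~\ref{prop:overlap}.

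\subsection{Properties of dense subcomplexes}
In this subsection, $J\subset S\in\mathcal S$ is non-empty and connected, with $v=v(J)$ and $\delta=\delta(J)$. A vertex of $J$ is \emph{complete} if all facets of $S$ containing it belong to $J$.

\begin{lemma}\label{lem:def}
We have $\delta\ge2$, and $\delta\ge d+1$ unless $J=S$. At most $(d+2)\delta$ vertices of $J$ are incomplete.
\end{lemma}
\begin{proof}
Let $d=2$. The graph of $J$ is a connected plane graph. Suppose that it has $h$ regions besides the triangles of $J$, with total boundary length $b\ge3h$. Euler's formula gives $\delta=2+b-2h\ge2+b/3$. Every incomplete vertex lies on one of these regions, and $h\ge1$ unless $J=S$.

Let $d\ge3$. Then $S$ bounds a $(d+1)$-ball $\mathcal B$, built by adding first the spine and then the stacked vertices one at a time. Each vertex $u>d+1$ has exactly $d+1$ earlier neighbours, which form a face $P_u$. The sets $P_u+u$ are the top simplices of $\mathcal B$. The $P_u$ are distinct, and only $P_{d+2}$ is a facet of $S$. For $u\ne d+2$, the other top simplex containing $P_u$ is $P_{u'}+u'$, where $u'$ is the last vertex of $P_u$.

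Let $W$ be the vertex set of $J$. Call $u\in W$ \emph{supported} if $P_u$ is defined and lies in $W$, and let $\nu\ge d+1$ be the number of unsupported vertices of $W$. Consider the $d$-dimensional faces of $\mathcal B$ inside $W$. A supported vertex is the last vertex of $d+1$ of them, an unsupported vertex of at most one, and the first $d$ vertices of $W$ of none. These faces consist of the members of $J$, the sets $P_u$ with $u\ne d+2$ supported, and $h$ \emph{further faces}. Therefore
\[
|J|+(v-\nu-1)+h\le(d+1)(v-\nu)+\nu-d,
\]
which gives $\delta\ge(d-1)\nu+h-1\ge\nu+h$.

Now let $w$ be incomplete. If all top simplices containing $w$ lie in $W$, then $w$ is in a further face. If none does, then $w$ is unsupported. Otherwise, two top simplices $P_u+u$ and $P_{u'}+u'$ as above share the face $P_u\ni w$, and exactly one of them lies in $W$. Then either $u\notin W$ and $P_u$ is a further face, or $u'$ is unsupported. So there are at most $(d+2)(\nu+h)$ choices for $w$.
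\end{proof}

Call a block \emph{touched} if it contains a vertex of $J$, and \emph{full} if it consists of complete vertices of $J$. Touched blocks that are not full are \emph{partial}. The touched blocks form an interval of length at most $(d+2)v$. Every block induces a connected graph, and all neighbours of a complete vertex are vertices of $J$. Hence every partial block contains an incomplete vertex, and
\begin{equation}\label{eq:partial}
\text{at most }C\delta\text{ blocks are partial.}
\end{equation}

\begin{lemma}\label{lem:number}
For every $\eta>0$ there is $C_\eta$ such that at most $nC_\eta^\delta e^{\eta v}$ connected sets $J\subset S$ have $v$ vertices and deficiency $\delta$.
\end{lemma}
\begin{proof}
The set $J$ is determined by the interval of touched blocks, the set of partial blocks, and its facets in these. This leaves at most $n(d+2)v\binom{(d+2)v}{\le C\delta}C^\delta$ choices. Apply~\eqref{eq:binom} with a small constant $z$.
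\end{proof}

\subsection{Proof of Lemma~\ref{lem:emb}}
\begin{proof}[Proof of Lemma~\ref{lem:emb}]
The first assertion follows by applying~\eqref{eq:partial} to each component. For the second, let $D=t+2d+4$, and call $j$ \emph{deep} if the blocks $j-D,\dots,j+D$ exist and are full. Let $\iota$ embed $J$ into $S'$, and let $j$ be deep. We claim that $\iota$ acts on $\sigma_j$ as a translation $i\mapsto i+s$, and maps the filling of $G_j$ in $S$ onto the filling of $G_{j+s}$ in $S'$.

In $J$, the spine vertices $j-D,\dots,j+D+d+1$ span the $(d+1)$-th power of a path. To separate two of them in this graph, one must delete $d+1$ vertices between them. Suppose that one of $j,\dots,j+2d+3$ is mapped into some $U_k$. Since $|U_k\cup G_k|\le t+d+2$, on each side of it there is a vertex mapped outside $U_k\cup G_k$. As $G_k$ separates $U_k$ from the rest of $S'$, at least $2(d+1)$ vertices are mapped into $G_k$, which is impossible. Thus $\sigma_j,\dots,\sigma_{j+d+2}$ are mapped to cliques in the spine, and hence to consecutive sets $\sigma_k$ in increasing or decreasing order. As $\sigma_i\setminus\sigma_{i+1}=\{i\}$, the map $\iota$ is a translation or a reflection on $\sigma_j$.

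The link of a complete vertex is mapped onto the link of its image, because no sphere properly contains another of the same dimension. Each $U_k$ induces a connected graph, and its set of outside neighbours is $G_k$. Hence $\iota(U_j)$ is a component of the graph of $S'$ after deleting $\iota(G_j)$. The set $\iota(G_j)$ is not an interval, so the rest of the spine stays connected. It follows that $\iota(U_j)=U_k$ and $\iota(G_j)=G_k$ for some $k$. Since $d\ge2$, no reflection maps $G_j$ to $G_k$. This proves the claim. Note that $s$ determines $\iota$ on $U_j$, as a filling has no non-trivial automorphism fixing its boundary.

We now partition the vertices of $J$, in analogy with the consistent partitions of~\cite{MPPS}. Each maximal interval $I$ of deep indices gives the part $\bigcup_{j\in I}(U_j+j)$, and all other vertices are singletons. By~\eqref{eq:partial} there are at most $C\delta(J)$ parts, and
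\[
\sum_{j\text{ deep}}(t_j+1)\ge v(J)-C\delta(J).
\]
On a part of the first kind, the shift $s$ is constant. In each component, there are at most $n$ choices for the shift or image of a first part. Each later part can be taken adjacent to an earlier one. It then has at most $C$ choices, since adjacent vertices of $S'$ share a block. This gives at most $n^{c(J)}C^{\delta(J)}$ candidate injections, independently of $S'$. A candidate prescribes a different filling of $S'$ for each deep $j$, so it is an embedding with probability at most $\prod_{j\text{ deep}}\phi_{t_j}^{-1}\le C^{\delta(J)}(\gamma')^{-v(J)}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:overlap}}
\begin{proof}[Proof of Proposition~\ref{prop:overlap}]
If $v(J)=v$, then $\Prob(J\subset\Sigma)$ is the expectation in Lemma~\ref{lem:emb} divided by $n!/(n-v)!\ge(n/e)^v$. Let $\rho=e/(\gamma'np^d)=\gamma/(\gamma'\lambda^d)<1$. Then $p^{-|J|}L^{\delta(J)}\Prob(J\subset\Sigma)$ is at most the product, over the components $J'$ of $J$, of
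\[
\varphi(J')=np^d\,(CLp)^{\delta(J')}\rho^{v(J')}.
\]
So the expectation in the proposition is at most $\exp(\sum\varphi(J'))$, where the sum is over all non-empty connected $J'\subset S$. Choose $\eta>0$ with $\rho e^\eta<1$. Since $np^d=O(1)$, Lemmas~\ref{lem:def} and~\ref{lem:number} give
\[
\sum\varphi(J')\le O(\rho^n)+O(n)\sum_{v\ge1}(\rho e^\eta)^v\sum_{\delta\ge d+1}(CC_\eta Lp)^\delta=O(np^{d+1})=o(1).\qedhere
\]
\end{proof}

\section{Reducible spheres}\label{sec:reducible}
From now on $d\ge3$. We describe a sphere as a tree of simple pieces with some additional gluings, each of which closes a cycle around a face. Such gluings are cheap to record, a principle that underlies the enumeration of locally constructible spheres~\cite{DJ,BZ,benedetti}.

\subsection{Closing gluings}
An \emph{assembly} consists of disjoint spheres of equal dimension, called \emph{cells}, and a set of \emph{gluings}. A gluing is a bijection between the vertex sets of two facets, and each facet is in at most one gluing. A \emph{flag} is a facet of a cell together with a codimension-one face $\varrho$ of that facet. The \emph{walk} from a flag moves to the other facet of the same cell that contains $\varrho$. If that facet is glued, the walk crosses the gluing, carries $\varrho$ along, and repeats.

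Suppose that the gluings are linearly ordered. A gluing is \emph{closing} if the walk from a flag of one of its facets reaches its other facet by crossing only earlier gluings, and the gluing agrees on $\varrho$ with the bijection carried by the walk.

\begin{lemma}\label{lem:closing}
Fix an assembly with $T$ flags. There are at most $\binom T{\le q}^2$ ways to add at most $q$ gluings so that, for some order of all gluings, each added gluing is closing.
\end{lemma}
\begin{proof}
For each added gluing, record the initial flag of its walk and the number of steps made inside cells. The gluing is the latest one on the resulting closed walk, so different gluings give disjoint closed walks. Thus the lengths sum to at most $T$, and they can be recorded through their partial sums. To recover the gluings, repeatedly find a recorded flag whose walk can be followed for the recorded length through known gluings, and glue its two ends. The earliest unknown gluing can always be found in this way.
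\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}
\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $\Delta$ have $n$ vertices and excess $\xi$. We decompose it recursively. If a move applies, we make it. If not, and there is a missing facet, we split the sphere as a connected sum. Both summands then have positive excess, since a stacked summand would allow an unstacking. The process ends with at most $\max\{1,\xi\}$ \emph{terminal} spheres, each irreducible or the boundary of a simplex. Their excesses sum to at most $\xi$. There are at most $n-d-2$ unstackings and at most $\xi$ other moves.

Reversing the process, we build for each sphere $\Gamma$ in it an assembly with two properties. First, $\Gamma$ is obtained by identifying vertices along the gluings and deleting the glued facets. Second, the walk from any flag of $\Gamma$ ends at the other facet of $\Gamma$ containing the same ridge.
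\begin{itemize}
\item A terminal sphere is a single cell.
\item For a connected sum, we join the two assemblies by one gluing.
\item To undo (R1), we glue a new cell $\partial(\sigma\cup B)$ along the facets of $\partial\sigma*B$. To undo (R2), we glue a new cell $\partial B*\partial(Z+w)$ along the facets of $\partial B*Z$.
\end{itemize}
Each step preserves both properties, because it only creates, extends or concatenates the walks of the ridges that remain. When a move is undone, the facets being glued are pairwise adjacent. By the second property, all these gluings except the first are closing. An unstacking needs just one gluing. So the assembly for $\Delta$ consists of a tree of cells and at most $d\xi$ closing gluings.

At most $n+2\xi-1$ cells are boundaries of simplices; call the others \emph{special}. There are at most $2\xi$ special cells, and by Proposition~\ref{prop:irr} they have $O(\xi)$ facets in total. Root the tree, and scan in breadth-first order the facets of each cell other than the one glued to its parent. At most $T=(d+1)n+C\xi$ facets are scanned. For each, we record whether it carries no child, a simplex boundary or a special cell. A simplex boundary can be attached in only one way up to isomorphism. By Proposition~\ref{prop:irr}, there are at most $C^\xi n^{\theta_0\xi}$ choices for the sequence of special cells with their attaching maps. With Lemma~\ref{lem:closing}, and a factor $2$ for the kind of the root, the number of possible $\Delta$ is at most
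\[
2\binom T{\le n+2\xi}\binom T{\le2\xi}\binom{CT}{\le d\xi}^2C^\xi n^{\theta_0\xi}.
\]
By~\eqref{eq:binom} with $z=1/d$, the first binomial sum is at most $\gamma^nC^\xi$. By~\eqref{eq:binom} with $z=n^{-\eta}$, the others contribute at most $e^{o(n)}C^\xi n^{(2d+2)\eta\xi}$. The theorem follows with $\theta=\theta_0+(2d+3)\eta$ for a small constant $\eta>0$.
\end{proof}

\section{Irreducible spheres}\label{sec:irr}
Let $\Delta$ be irreducible, with $m$ vertices, $N$ facets and excess $\xi$. We first describe the neighbourhood of a facet, and then prove Proposition~\ref{prop:irr} for $d\in\{3,4\}$. Since $N\le dm+\xi$, its first assertion amounts to $m=O(\xi)$.

\subsection{Classes of a facet}
For a vertex $x$ of a facet $F$, let $F_x=F-x+x^*$ be the other facet containing $F-x$. We call $x^*$ the \emph{opposite} of $x$ in $F$. Grouping vertices with the same opposite partitions $F$ into \emph{classes}. If $A$ is a class with opposite $y$, then $\lk(F\setminus A)$ contains $\partial(A+y)$, and so equals it.

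\begin{lemma}\label{lem:classes}
Every facet of $\Delta$ has at least three classes, each of size at most $d-2$. In particular, no edge has the boundary of a simplex as its link.
\end{lemma}
\begin{proof}
Let $A$ be a largest class of $F$, with opposite $y$, and put $B=A+y$ and $\sigma=F\setminus A$. We have $\sigma\ne\emptyset$, as $\Delta\ne\partial B$. If $\sigma$ is a single class with opposite $y'$, then $\lk A=\partial(\sigma+y')$ does not contain $y$. So $B$ is not a face and (R1) applies. Hence there are at least three classes. Suppose that $\sigma=\{u,v\}$. As (R1) does not apply, $B$ is a face. Then all proper subsets of $B+u$ are faces, so $B+u=F-v+y$ is a facet. This gives $v^*=y$, although $v\notin A$.
\end{proof}

\begin{corollary}\label{cor:size}
If $d\ge4$, then $m\le(d+1)\xi$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:classes}, no vertex link is stacked. The lower bound theorem, applied to the links and then to $f_1$, gives
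\[
m\le\sum_v\xi(\lk v)=(d+1)N-2(d-1)f_1+(d+1)(d-2)m\le(d+1)\xi.\qedhere
\]
\end{proof}

\subsection{Dimensions three and four}
The next lemma is a binomial form of the separation index bound of Burton, Datta, Singh and Spreer~\cite{BDSS}. For $d=3$, the averaging that follows it is the one behind Bagchi's bound on $\mu$-numbers~\cite[Theorem 1.10]{bagchi}.

\begin{lemma}\label{lem:planar}
Let $L$ be a $2$-sphere with $k$ vertices, let $U$ contain each vertex independently with probability $q$, and let $c(U)$ be the number of components of $L[U]$. Then
\[
\E\,c(U)\le1-(1-q)^4+(k-4)q(1-q)^3.
\]
If $L$ has no vertex of degree $3$, the two sides are different polynomials in $q$.
\end{lemma}
\begin{proof}
For $k=4$ we have equality. For $k>4$, it is classical that some edge $uv$ has exactly two common neighbours, so that contracting it gives a $2$-sphere. Put $U_0=U\setminus\{u,v\}$. The contraction lowers the expectation by
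\[
q(1-q)\,\E\big(c(U_0+u)+c(U_0+v)-c(U_0)-c(U_0+u+v)\big)=q(1-q)\,\E(1-Z),
\]
where $Z$ counts the components of $L[U_0]$ adjacent to both $u$ and $v$. As $\Prob(Z=0)\le(1-q)^2$, the inequality follows by induction.

For $|U|\le3$, we have $c(U)=|U|-\#\{\text{edges in }U\}+\#\{3\text{-cycles in }U\}$. So the coefficient of $q^3$ on the left is the number of $3$-cycles of $L$, while on the right it is $3k-8$. If these agree, then $L$ has $k-4$ separating triangles. Cutting along them leaves $k-3$ spheres with $4(k-3)$ vertices in total. All are then tetrahedra, so $L$ is stacked and has a vertex of degree $3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:irr} for $d\in\{3,4\}$]
Order the vertices by independent uniform times in $[0,1]$. For a face $\sigma$ with $d-2$ vertices, $\lk\sigma$ is a $2$-sphere. Let $k_\sigma$ be its number of vertices. Let $U_\sigma$ be the set of those that precede the last vertex of $\sigma$, and let $H_\sigma$ be the graph that $\lk\sigma$ induces on the others. The edges of $H_\sigma$ correspond to the ridges whose first $d-2$ vertices form $\sigma$.

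We order the ridges by taking the faces $\sigma$ lexicographically. Within $H_\sigma$, we fix a spanning forest. We list first the edges outside it, whose ridges we call \emph{open}, and then the forest edges by repeatedly removing a leaf. If a forest edge is removed with the leaf $x$, then its ridge is the last one around the hinge $\sigma+x$. Regard $\Delta$ as an assembly with cells $\partial F$, for facets $F$, and with one gluing for each ridge. This assembly determines $\Delta$, and every ridge that is not open is closing. In particular, the open ridges connect the dual graph. Write their number as $N-1+\omega$, where $\omega\ge0$.

The number of open edges of $H_\sigma$ is one less than its number of regions. Each region is a triangle of $\lk\sigma$ avoiding $U_\sigma$, or contains a component of $(\lk\sigma)[U_\sigma]$. Every facet of $\Delta$ gives exactly one such triangle, so $\omega\le1+\sum_\sigma(c(U_\sigma)-1)$. The time of the last vertex of $\sigma$ has density $1$ if $d=3$, and $2q$ if $d=4$. Integrating Lemma~\ref{lem:planar} yields
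\begin{align*}
\E\,\omega&\le1+\sum_\sigma\frac{k_\sigma-8}{20}=1+\frac{2f_1-8m}{20}=\frac\xi{10}&&(d=3),\\
\E\,\omega&\le1+\sum_\sigma\frac{k_\sigma-6}{30}=1+\frac{3f_2-6f_1}{30}=\frac\xi{10}&&(d=4).
\end{align*}
Here we used the Dehn--Sommerville relations: $f_1=N+m$ for $d=3$, and $f_1=N/2+3m-6$ and $f_2=2N+2m-4$ for $d=4$. They also show that $N\le m^2$.

We next show $m=O(\xi)$. By Corollary~\ref{cor:size}, we may assume that $d=3$ and $\xi\le m$. Then $2f_1\le10m$, so at least $m/2$ vertex links have at most $20$ vertices. By Lemma~\ref{lem:classes}, no link has a vertex of degree $3$. For each of these small links, the integrated inequality is therefore strict by at least an absolute constant $\eta>0$. Hence $0\le\E\,\omega\le\xi/10-\eta m/2$, as required.

Finally, fix an order with $\omega\le\xi/10$. There are at most $C^N$ trees of $N$ simplices. The other open ridges can be added in at most $\sum_{i\le\xi/10}(CN^2)^i/i!\le e^N(CN)^{\xi/10}$ ways, and the closing ridges in at most $C^N$ ways by Lemma~\ref{lem:closing}. As $N\le\min\{C\xi,n^2\}$, the proposition holds with $\theta_0=1/5$.
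\end{proof}

\section{Irreducible spheres in higher dimensions}\label{sec:high}
Let $d\ge5$. In Section~\ref{sec:code} we assign each facet a price, which measures how many vertex names are needed to describe it. Section~\ref{sec:random} bounds the expected price in a random order, and Section~\ref{sec:tight} improves this bound for one type of facet. We combine these results in Section~\ref{sec:finish}.

\subsection{Encoding a sphere}\label{sec:code}
Let $\Delta$ be a sphere on $[m]$ with $N$ facets, and let $K\ge3$ be a large constant. Constants written $C$ do not depend on $K$. A hinge $\tau$ is \emph{long} if $\ell(\tau)>K$, and \emph{short} otherwise. Put $\alpha(\tau)=\log_m\ell(\tau)\le1$ if $\tau$ is long, and $\alpha(\tau)=0$ if it is short. Since $\sum_\tau\ell(\tau)=\binom{d+1}2N$, there are at most $CN/K$ long hinges. For a face $\sigma$ with $d-2$ vertices, the planarity of $\lk\sigma$ gives
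\begin{equation}\label{eq:planar}
\sum_{\tau\supset\sigma}\ell(\tau)\le6m.
\end{equation}

Given a linear order of the facets, the \emph{price} of a facet $F$ is the least of the following values.
\begin{itemize}
\item[(P1)] $2-\alpha(\tau)$, for a hinge $\tau\subset F$.
\item[(P2)] $1-\alpha(\tau)$, for an earlier facet $P=F_x$ and a hinge $\tau$ with $x\in\tau\subset F$.
\item[(P3)] $\alpha(\tau)$, for earlier facets $P,Q$ with $F\subset P\cup Q$ and a hinge $\tau\subset P\cap Q$.
\end{itemize}
The price of a set of facets is the sum of their prices.

\begin{lemma}\label{lem:code}
There is a constant $C_K$ such that at most $C_K^N\,m^{\Phi+CN/K}$ spheres on $[m]$ with $N$ facets have an order of total price at most $\Phi$.
\end{lemma}
\begin{proof}
We describe $\Delta$ by its long hinges and their degrees, together with records of the following five kinds. Each record \emph{settles} some facets and has a \emph{cost}.
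\begin{itemize}
\item[(a)] A facet containing a long hinge $\tau$, at cost $2-\alpha(\tau)$.
\item[(b)] A set of at most $2K$ facets. The cost is its number of vertices.
\item[(c)] Given a settled facet $P$, a set of fewer than $K$ facets. The cost is its number of vertices outside $P$.
\item[(d)] Given a settled facet $P$, a facet $F$ as in (P2), at cost $1-\alpha(\tau)$.
\item[(e)] Given settled facets $P,Q$, a facet $F$ as in (P3), at cost $\alpha(\tau)$.
\end{itemize}

\emph{Choosing the records.} We go through the facets in order. Those already visited but not settled are kept in disjoint \emph{clusters} of fewer than $K$ facets. We maintain that a cluster of price $\pi$ covers at most $\pi+d-1$ vertices. The next facet $F$ is treated according to the rule that gives its price.

For (P1), we settle $F$ by (a) if $\tau$ is long. Otherwise $F$ forms a new cluster, with price $2$ and $d+1$ vertices.

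For (P2), we use (d) if $P$ is settled. Suppose that $P$ is in a cluster of price $\pi$. If $\tau$ is short, we add $F$ to this cluster. If $\tau$ is long, we settle $F$ by (a), and then the cluster by (c) from $F$. As $F$ contains $d$ vertices of the cluster, the two records cost at most $(2-\alpha(\tau))+(\pi-1)$, which is the price of the facets settled.

For (P3), suppose first that neither $P$ nor $Q$ is settled. Then we unite their clusters and add $F$. This keeps the invariant, since two different clusters share the $d-1$ vertices of $\tau$. If exactly one of $P,Q$ is settled, we use it to settle the cluster of the other by (c), at a cost of at most its price. Once both are settled, we use (e).

Whenever a cluster reaches size at least $K$, we settle it by (b). This happens at most $N/K$ times, and each time the cost exceeds the price by at most $d-1$. At the end, if nothing is settled, we settle one cluster by (b). As the dual graph is connected, the remaining clusters can be settled one by one by (c) from adjacent facets. We obtain at most $N$ records, with total cost at most $\Phi+(d-1)(N/K+1)$.

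\emph{Counting.} We give a random procedure, depending only on $m$, $N$ and $K$, that outputs each such $\Delta$ with probability at least $C_K^{-N}m^{-\Phi-CN/K}$. This proves the lemma. The procedure stops if its guesses become inconsistent.

It first guesses the long hinges and their degrees, and is right with probability at least $C^{-N}m^{-CN/K}$. For each long hinge $\tau$ of degree $\ell$, it then guesses the number $j\le\ell$ of records (a) at $\tau$, and the unordered set of $j$ pairs that extend $\tau$ to these facets. It is right with probability at least
\[
\frac{j!}{(\ell+1)m^{2j}}\ge e^{-2\ell}\Big(\frac\ell{m^2}\Big)^j=e^{-2\ell}m^{-(2-\alpha(\tau))j}.
\]
The factors $e^{-2\ell}$ multiply to at least $C^{-N}$. Next it guesses the records (b), and puts all facets found so far in a list.

The procedure now scans the list. At each facet $P$, it guesses the records (c), (d) and (e) for which $P$ is the last given facet in the list, and appends the facets that they settle. A coin toss decides whether another record follows. If all guesses are right, then by induction along the order in which the records were chosen, every record is reached.

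For each record (b)--(e), there are $O_K(1)$ choices for its kind, its shape and the roles of the vertices of $P$. In (b) and (c), and in (d) with $\tau$ short, the other vertices are guessed uniformly from $[m]$. In (d) with $\tau$ long, the face $\sigma=\tau-x\subset P$ is known, and each long hinge $\tau'\supset\sigma$ is guessed with probability $\ell(\tau')/(6m)$, which is possible by~\eqref{eq:planar}. In (e), the other given facet is guessed uniformly among the at most $Km^{\alpha(\tau)}$ listed facets containing $\tau$. So a record of cost $s$ is guessed correctly with probability $\Omega_K(m^{-s})$. Multiplying these bounds and using $m\le N$ completes the proof.
\end{proof}

\subsection{A random order}\label{sec:random}
Now let $\Delta$ be irreducible. Order the vertices by independent uniform times in $[0,1]$, and identify vertices with their times in comparisons. A facet $P$ precedes a facet $Q$ if the first vertex of $P\triangle Q$ lies in $P$. The earlier neighbours of $F$ are then the facets $F_x$ with $x$ in
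\[
R(F)=\{x\in F:x^*<x\}.
\]
The sets $A+y$, for the classes $A$ of $F$ and their opposites $y$, are disjoint. So the sets $R(F)\cap A$ are independent. Each has a uniformly distributed size in $\{0,\dots,|A|\}$, and is uniform given its size.

Call a pair $\{x,x'\}\subset F$ \emph{long} if the hinge $F-x-x'$ is long. A pair inside one class gives a hinge of degree $3$, so it is not long. Call $F$ \emph{exceptional} if two of its long pairs intersect. Such a facet corresponds to a triangle of a two-dimensional link that contains an edge between two vertices of degree greater than $K$. By planarity, each link has at most three times as many such edges as such vertices. Hence there are at most $CN/K$ exceptional facets.

Let $\alpha(F)$ be the largest $\alpha(\tau)$ over the hinges of $F$. If $F$ has class sizes $s_1\le\dots\le s_k$, we put
\[
\Pi=\prod_i(s_i+1),\qquad\psi_0(F)=\frac{k+2}\Pi,\qquad\psi_1(F)=\frac1\Pi\Big(1+\frac1{s_1}+\frac1{s_2}+\frac12\sum_i\frac1{s_i}\Big).
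\]
Since $k\ge3$, we have $\psi_1(F)\le\psi_0(F)-1/(2\Pi)$.

Fix a hinge $\tau=F-u-u'$ that attains $\alpha=\alpha(F)$, with $u$ and $u'$ in different classes. Define the \emph{basic price} of $F$ to be
\[
\begin{cases}
2-\alpha&\text{if }R(F)=\emptyset,\\
1-\alpha&\text{if }R(F)=\{x\}\text{ with }x\in\tau,\\
1&\text{if }R(F)=\{u\}\text{ or }R(F)=\{u'\},\\
\alpha&\text{if }R(F)\text{ is a long pair},\\
0&\text{otherwise.}
\end{cases}
\]

\begin{lemma}\label{lem:basic}
If $F$ is not exceptional, its price is at most its basic price, whose expectation is at most $(1-\alpha)\psi_0(F)+\alpha\psi_1(F)$.
\end{lemma}
\begin{proof}
If $|R(F)|\le1$, we use (P1) or (P2). For distinct $x,x'\in R(F)$, rule (P3) applies with $F_x$, $F_{x'}$ and the hinge $F-x-x'$. Any three vertices of $F$ contain a pair that is not long. This proves the first claim.

Write $s(x)$ for the size of the class of $x$. The set $R(F)$ equals $\emptyset$, $\{x\}$ or a long pair $\{x,x'\}$ with probability $1/\Pi$, $1/(s(x)\Pi)$ or $1/(s(x)s(x')\Pi)$, respectively. The long pairs are disjoint, so
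\[
\sum_{\{x,x'\}\text{ long}}\frac1{s(x)s(x')}\le\frac12\sum_{x\in F}\frac1{s(x)^2}=\frac12\sum_i\frac1{s_i}.
\]
The second claim follows, as $\sum_x1/s(x)=k$ and $1/s(u)+1/s(u')\le1/s_1+1/s_2$.
\end{proof}

For fixed $k$, the product $\Pi$ is smallest when the sizes are as unequal as possible. By Lemma~\ref{lem:classes}, this gives $\Pi\ge6(d-1)$ for $k=3$. For $k\ge4$ it gives $\Pi\ge2^{k-1}(d+3-k)$, and the resulting bound on $\psi_0$ decreases in $k$. Thus
\begin{equation}\label{eq:psi}
\psi_0(F)\le\frac5{6(d-1)}\quad\text{if }k=3,\qquad\psi_0(F)\le\frac3{4(d-1)}\quad\text{if }k\ge4.
\end{equation}
Both bounds are below $1/d$ when $d\ge7$.

\subsection{Dimensions five and six}\label{sec:tight}
Let $d\in\{5,6\}$, and call a facet \emph{tight} if its class sizes are $1$, $2$ and $d-2$. These are the only facets with $\psi_0\ge1/d$. We show that irreducibility creates further opportunities to use (P3) at them. Put $g=0.21/24$ if $d=5$, and $g=1/11!$ if $d=6$.

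\begin{lemma}\label{lem:tight}
Let $F$ be tight. With probability at least $g$, it has exactly one earlier neighbour $P$, and there is an earlier facet $Q$ such that $F\subset P\cup Q$ and $P\cap Q$ contains a hinge.
\end{lemma}
\begin{proof}
Let the classes of $F$ be $A$, $\{u,v\}$ and $\{w\}$, with opposites $y$, $z$ and $w^*$. Put $B=A+y$ and $Z=\{u,v,z\}$. A vertex outside $B\cup Z\cup\{w,w^*\}$ is \emph{fresh}. For $x,x'\in F$ in different classes, let $r(x,x')$ be the opposite of $x'$ in $F_x$, so that
\[
Q(x,x')=F-x-x'+x^*+r(x,x')
\]
is a facet. Call $\{x,x'\}$ \emph{square} if the hinge $F-x-x'$ has degree $4$. The link of this hinge is a cycle containing the path $x^*,x',x,x'^*$. So the pair is square if and only if $r(x,x')=x'^*$. Otherwise, $r(x,x')$ is fresh or is the opposite of the third class.

Suppose that $r(x,x')$ is fresh and $x\ne w$. Let $E(x,x')$ be the event that $r(x,x')<\min\{x,x'\}$ and $R(F)=\{b\}$ for some $b\ne x$ in the class of $x$. On this event, $Q=Q(x,x')$ precedes $F$, contains $b$, and shares the hinge $F-b-x-x'+x^*$ with $P=F_b$. So the event in the lemma occurs.

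For $d=5$, we compute the probability of $E(x,x')$. Let $s$ and $s'$ be the sizes of the classes of $x$ and $x'$. With probability $1/24$, the set $R(F)$ is a singleton in the class of $x$. Given this, the rank of $x$ among its class and $x^*$ is uniform on $\{1,\dots,s-1,s+1\}$, and we need it to be at most $s-1$. The rank of $x'$ among its class and $x'^*$ is uniform on $\{1,\dots,s'\}$. Hence
\[
24\,\Prob(E(x,x'))=\frac1{ss'}\sum_{i=1}^{s-1}\sum_{j=1}^{s'}\E\min\{T_i,T'_j\},
\]
where $T_i$ and $T'_j$ are the order statistics of independent uniform samples of sizes $s+1$ and $s'+1$. The values are as follows.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|l}
(s,s')&24\,\Prob(E(x,x'))\\\hline
(2,1)&\frac12\cdot\frac16=\frac1{12}\\
(3,1)&\frac13\big(\frac17+\frac5{21}\big)=\frac8{63}\\
(2,3)&\frac16\big(\frac7{56}+\frac{11}{56}+\frac{13}{56}\big)=\frac{31}{336}\\
(3,2)&\frac16\big(\frac7{56}+\frac{10}{56}+\frac{11}{56}+\frac{18}{56}\big)=\frac{46}{336}
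\end{array}
\]
Events whose first arguments lie in different classes are disjoint. We distinguish two cases, and state the probabilities for $d=5$.

\emph{Case 1: some pair $\{x,x'\}$ between $A$ and $\{u,v\}$ is not square.} If both $r(x,x')$ and $r(x',x)$ are fresh, then $E(x,x')\cup E(x',x)$ has probability $\frac{77}{336}\cdot\frac1{24}>g$. Otherwise, we may name the pair so that $r(x,x')=w^*$. Consider the event that $R(F)=\{w\}$ and $w^*$ is the first vertex of $B\cup Z\cup\{w,w^*\}$. It has probability $\frac29\cdot\frac1{24}>g$. On this event, $Q(x,x')$ precedes $F$, contains $w$, and shares the hinge $F-x-x'-w+w^*$ with $P=F_w$.

\emph{Case 2: all pairs between $A$ and $\{u,v\}$ are square.} Then $\lk w$ contains $\partial B*\partial Z$, and so equals it. As (R2) does not apply, $Z$ is a face. As (R1) does not apply to $\{u,v,w\}$, the set $B$ is a face too.

If $\{u,w\}$ and $\{v,w\}$ were both square, then $\lk A=\partial\{w,w^*\}*\partial Z$ would not contain $y$, although $B$ is a face. So we may assume that $\{u,w\}$ is not square. If $\{x,w\}$ were square for all $x\in A$, then $\lk\{u,v\}=\partial\{w,w^*\}*\partial B$ would not contain $z$, although $Z$ is a face. So we can fix $x\in A$ such that $\{x,w\}$ is not square.

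If $r(u,w)=y$, then the $d-1$ vertices of $A+w$ all have opposite $y$ in $F_u$. If $r(x,w)=z$, then $F_x$ has only the two classes $B-x$ and $\{u,v,w\}$. Both contradict Lemma~\ref{lem:classes}, so $r(u,w)$ and $r(x,w)$ are fresh. Now $E(u,w)\cup E(x,w)$ has probability $\big(\frac1{12}+\frac8{63}\big)\frac1{24}=\frac{53}{252}\cdot\frac1{24}>g$.

For $d=6$ the same case analysis applies. Each event used is non-empty and depends on the relative order of at most $11$ vertices, so it has probability at least $1/11!$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:irr}}\label{sec:finish}
\begin{proof}[Proof of Proposition~\ref{prop:irr} for $d\ge5$]
We claim that the expected total price is at most $(\theta_1+C/K)N$, for some $\theta_1<1/d$ that does not depend on $K$. Exceptional facets contribute at most $CN/K$, since every price is at most $2$. For $d\ge7$, the claim then follows from Lemma~\ref{lem:basic} and~\eqref{eq:psi}.

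Let $d\in\{5,6\}$. On the event of Lemma~\ref{lem:tight}, the basic price of $F$ is at least $1-\alpha(F)$, while its price is at most $\alpha(P)$. So for a tight facet that is not exceptional, we may subtract
\[
g\Big(1-\alpha(F)-\sum_{x\in F}\alpha(F_x)\Big)
\]
from the bound in Lemma~\ref{lem:basic}. We charge each term $g\alpha(F_x)$ to the facet $F_x$, which receives at most $d+1$ such terms. A facet that is not exceptional then contributes at most a convex combination, with weights $1-\alpha(F)$ and $\alpha(F)$, of
\begin{equation}\label{eq:ends}
\psi_0(F)-g\cdot\mathbf 1_{F\text{ tight}}\qquad\text{and}\qquad\psi_1(F)+(d+1)g.
\end{equation}

For $d=6$, a tight facet has $\psi_0=1/6$ and $\psi_1\le1/6-1/60$. Every other facet has $\psi_1\le\psi_0\le5/32$. So both values in~\eqref{eq:ends} are below $1/6$. For $d=5$, Lemma~\ref{lem:classes} leaves six lists of class sizes.
\[
\renewcommand{\arraystretch}{1.4}
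\begin{array}{c|cccccc}
\text{sizes}&1,2,3&2,2,2&1,1,1,3&1,1,2,2&1,1,1,1,2&1,1,1,1,1,1\\\hline
\psi_0&\frac5{24}&\frac5{27}&\frac3{16}&\frac16&\frac7{48}&\frac18\\
\psi_1&\frac{41}{288}&\frac{11}{108}&\frac7{48}&\frac18&\frac7{64}&\frac3{32}
\end{array}
\]
The first value in~\eqref{eq:ends} is at most $4.79/24<1/5$, and the second is at most $7/48+6g=4.76/24<1/5$. This proves the claim.

Fix $K$ so large that Lemma~\ref{lem:code} bounds the number of irreducible spheres on $[m]$ with $N$ facets by $C_K^Nm^{\theta_0N}$, with $\theta_0<1/d$. Each isomorphism class has at least $m!/((d+1)!N)$ labellings. So the number of classes is at most
\[
(CC_K)^Nm^{\theta_0N-m}\le(CC_K)^Nm^{\theta_0\xi},
\]
because $\theta_0N-m\le\theta_0(N-dm)\le\theta_0\xi$. By Corollary~\ref{cor:size}, we have $m\le N\le C\xi$. Summing over $m\le\min\{n,C\xi\}$ completes the proof.
\end{proof}

\appendix
\section{Appendix: first moment bounds}\label{sec:appendix}
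\begin{proof}[Proof of the remaining statements in Theorems~\ref{thm:main} and~\ref{thm:threshold}]
Fix $\lambda>0$ and let $p=\lambda p^*$. For $d\ge3$, Theorem~\ref{thm:count} bounds the following sum over all spanning spheres:
\begin{equation}\label{eq:first}
\sum_\Delta p^{|\Delta|}\le n!\,(\gamma+o(1))^np^{N_0}\sum_{\xi\ge0}(n^\theta p)^\xi=(\lambda+o(1))^{dn}.
\end{equation}
For $d=2$, every sphere has $N_0$ facets, and the same bound follows from Tutte's formula. Taking $\lambda=1-\varepsilon$ completes the proof of Theorem~\ref{thm:threshold}.

A sphere with $N\ge N_0$ facets has volume at most $W=an^{1-1/d}$ with probability at most $W^N/N!\le(eW/N_0)^N$. Since $eW/N_0=(a/a_d+o(1))p^*$, it follows from~\eqref{eq:first} that the expected number of spanning spheres of volume at most $W$ is at most $(a/a_d+o(1))^{dn}$. Markov's inequality completes the proof of Theorem~\ref{thm:main}.
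\end{proof}

\end{document}
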